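\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Iterates of Rational Maps]{Iterates of Rational Maps and Algebraic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the iterates of a dominant rational self-map of a complex projective variety satisfy a common algebraic partial differential equation if and only if the map preserves a non-scalar tensor field up to a factor, or a pluricanonical form up to a constant. This extends the one-dimensional theorems of Ritt, Boshernitzan--Rubel and Casale to all dimensions. In particular, we compute the Malgrange pseudogroup of every H\'enon map, and of every birational surface map of dynamical degree greater than one which does not come from a torus.
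\end{abstract}

\maketitle

\section{Introduction and Main Results}

\noindent
In 1926, Ritt~\cite{Ritt} found all rational functions whose Poincar\'e functions satisfy an algebraic differential equation. Boshernitzan and Rubel~\cite{BR} turned this into a statement about iteration. They called a family of functions \emph{coherent} if a single non-trivial algebraic differential equation holds for all its members. For a rational function $f$ of degree $d\geq 2$, the iterates $f^m$ are coherent precisely when $f$ is conjugate to $z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`es map. Each of these maps multiplies some meromorphic differential, such as $dz/z$ or $dz^2/(1-z^2)$, by a constant. Bergweiler~\cite{Be} showed that the iterates of a transcendental entire function are never coherent.

The question reappeared in Malgrange's non-linear Galois theory~\cite{Ma}. There the role of the Galois group of a dynamical system is played by the pseudogroup defined by all algebraic differential equations which its iterates satisfy. Casale~\cite{Ca} proved that the rational functions of degree at least $2$ for which this pseudogroup is not the largest possible one are those in Ritt's list. In dimension two, Cantat and Loray~\cite{CL} computed the pseudogroup for the action of a mapping class group on cubic surfaces, and Casale and Davy~\cite{CD} treated a discrete Painlev\'e equation by confluence. For general birational surface maps, the results known to us concern equations of low order. A H\'enon map preserves no algebraic curve, by Bedford and Smillie~\cite{BS}, and no algebraic foliation, by Brunella~\cite{Br}. Cantat and Favre~\cite{CF} classified the birational maps of dynamical degree greater than one which do preserve a foliation.

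Here we characterize coherence for equations of any order and varieties of any dimension. Let $X$ be a smooth irreducible complex projective variety of dimension $n\geq2$, and let $f\colon X\dashrightarrow X$ be a dominant rational map. Let $J_k$ be the variety of $k$-jets of local biholomorphisms of $X$. We denote by
\[
\G_k(f)\subseteq J_k
\]
the Zariski closure of the set of $k$-jets of the iterates $f^m$, $m\geq0$, taken at all points where $f^m$ is locally biholomorphic. Up to changes over proper subvarieties of~$X$, the sequence $(\G_k(f))$ is the \emph{Malgrange pseudogroup} of~$f$. The iterates of $f$ are \emph{coherent} if $\G_k(f)\neq J_k$ for some~$k$.

There are two visible sources of coherence. Each rational representation $W$ of $\GL_n$ defines a bundle of tensors $W(X)$, whose rational sections can be pulled back by~$f$. We say that $f$ \emph{preserves a tensor field} if there are an irreducible $W$ with $\dim W>1$ and a rational section $s\neq0$ of $W(X)$ such that
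\begin{equation}\label{tensor}
f^*s=g\,s\qquad\text{for some }g\in\C(X).
\end{equation}
Invariant foliations, webs and conformal structures are examples. For $n=2$, condition~\eqref{tensor} says exactly that $f$ preserves a web, that is, a finitely-valued algebraic field of directions. Next, an \emph{eigenform} of degree $N\geq1$ is a rational section $\Theta\neq0$ of $K_X^{\otimes N}$ such that
\begin{equation}\label{eigen}
f^*\Theta=c\,\Theta\qquad\text{for some }c\in\C^*.
\end{equation}

\begin{theorem}\label{thm1}
The iterates of $f$ are coherent if and only if $f$ preserves a tensor field or has an eigenform.
\end{theorem}

When only the second alternative holds, we can list all the equations.

\begin{theorem}\label{thm2}
Suppose that $f$ preserves no tensor field but has an eigenform. Let $\Theta$ be an eigenform of least degree, with $c$ as in~\eqref{eigen}, and let $A$ be the Zariski closure of $\{c^m:m\geq0\}$ in $\C^*$. Then, for $k\geq1$, the set $\G_k(f)$ is the Zariski closure of the set of $k$-jets $\phi$ such that $\Theta$ is regular and non-zero at the source and target of~$\phi$, and
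\[
\phi^*\Theta\ \text{ and }\ a\,\Theta\ \text{ have the same $(k-1)$-jet for some }a\in A.
\]
\end{theorem}

For birational surface maps the hypothesis can be made explicit. Call such a map \emph{exceptional} if one of its iterates is the quotient, by a generically finite rational map, of an automorphism of an abelian surface or of the variety $(\C^*)^2$.

\begin{cor}\label{cor1}
Let $f$ be a non-exceptional birational surface map of dynamical degree greater than one. If $f$ has no eigenform, then $\G_k(f)=J_k$ for all~$k$. Otherwise $\G_k(f)$ is given by Theorem~\ref{thm2}.
\end{cor}

\begin{cor}\label{cor2}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree greater than one, with Jacobian $\delta$. Over $\C^2\times\C^2$, the set $\G_k(f)$ consists of all jets $\phi$ for which $\det D\phi$ has the $(k-1)$-jet of a constant $a$, subject to $a^q=1$ if $\delta$ is a root of unity of order~$q$.
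\end{cor}

Thus the iterates of $(x,y)\mapsto(y,\,y^2+b-\delta x)$ satisfy no algebraic differential equations apart from those imposed by the Jacobian, whatever $b$ and $\delta\neq0$ are. The theorems also apply to individual solutions of the difference equation defined by~$f$.

\begin{cor}\label{cor3}
Suppose that $f$ preserves no tensor field. Let $\psi$ be a holomorphic map from a right half-plane to $X$, with Zariski dense image, such that $\psi(z+1)=f(\psi(z))$. If $u_1,\dots,u_n\in\C(X)$ are algebraically independent, then the functions $u_i\circ\psi$ and all their derivatives are algebraically independent over~$\C$.
\end{cor}

We do not compute $\G_k(f)$ for maps which preserve a tensor field. The following case seems especially interesting.

\begin{question}
Let $f$ be a symplectic automorphism of positive entropy of a projective hyperk\"ahler manifold of dimension at least four. If $f$ does not come from a torus, does $\G_k(f)$ contain all symplectic jets?
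\end{question}

We outline the proof. The equations satisfied by the iterates single out a smallest invariant subbundle of the bundle of $k$-frames. By an argument going back to Lie and Cartan (see~\cite{SiSt}), either this subbundle is as large as Theorems~\ref{thm1} and~\ref{thm2} assert, or $f$ preserves a tensor field, or $f$ preserves a flat projective structure with arbitrary poles. The main point is to exclude the last case, without assuming anything about the poles, the indeterminacy set or the periodic points of~$f$. We use the following result.

\begin{theorem}\label{thm3}
Suppose that $f$ preserves no tensor field, and let $E$ be a flat connection on $X$ with $f^*E\cong E$. Then every composition factor of $E$ has finite differential Galois group.
\end{theorem}

For the shift, dilation and Mahler operators in one variable, such connections were described by Sch\"afke and Singer~\cite{SS}. Our proof rests on the fact that the harmonic maps attached to $E$ are canonical, so that the tensors derived from them are invariant under~$f$. The scheme of combining archimedean and non-archimedean harmonic maps is taken from work on fundamental groups of algebraic varieties, in particular that of Brunebarbe, Klingler and Totaro~\cite{BKT}; see also~\cite{CDY}.

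\subsection*{Conventions and notations}
A property holds at a \emph{very general} point if it holds outside a countable union of proper subvarieties. A \emph{flat connection on $X$} is an algebraic vector bundle with an integrable algebraic connection over a dense Zariski open subset, which may be shrunk at will. Irregular singularities are allowed. The differential of a non-constant $u\in\C(X)$ with $f^*u\in\C u$ satisfies~\eqref{tensor}. Hence no such $u$ exists if $f$ preserves no tensor field.

\section{Preliminaries}

\noindent
We first describe $\G_k(f)$ by a principal bundle and collect some facts about jet groups. We then state the results on harmonic maps that we need, and finally prove a lemma on invariant positive forms.

\subsection{Frames}\label{frames}
Let $D_k$ be the group of $k$-jets of biholomorphisms of $(\C^n,0)$. Let $R_k\to X$ be the principal $D_k$-bundle of $k$-jets at $0$ of local biholomorphisms from $\C^n$ to~$X$. Composition with $f$ is a dominant rational self-map $f_k$ of $R_k$ which commutes with the right action of~$D_k$.

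\begin{lemma}\label{reduction}
Suppose that every $f$-invariant rational function is constant, and let $k\geq1$. There are a dense Zariski open set $U\subseteq X$, an algebraic subgroup $G\subseteq D_k$ and an $f_k$-invariant principal $G$-subbundle $P\subseteq R_k|_U$ such that, for very general~$x$, the orbit of each $r\in P_x$ is Zariski dense in~$P$. Moreover,
\begin{equation}\label{gauge}
\G_k(f)=\overline{\{r'\circ r^{-1}:r,r'\in P\}}.
\end{equation}
The same holds with $(P,G)$ replaced by $(Pd,d^{-1}Gd)$, for any $d\in D_k$.
\end{lemma}

\begin{proof}
By a theorem of Amerik and Campana~\cite[Th\'eor\`eme~4.1]{AC}, there is a dominant rational map $\pi\colon R_k\dashrightarrow T$ with $\pi\circ f_k=\pi$ such that the orbit of a very general point is Zariski dense in its fiber. So $\C(T)$ is the field of $f_k$-invariant functions, and it is stable under~$D_k$. We may choose $T$ so that $D_k$ acts regularly on it and $\pi$ is equivariant; see~\cite{PV}.

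A $D_k$-invariant element of $\C(T)$ is an $f$-invariant function on $X$, hence constant. By Rosenlicht's theorem $T$ has a dense orbit, so we may take $T=G\backslash D_k$. The domain of $\pi$ is $D_k$-stable and therefore has the form $R_k|_U$. Let $P$ be the fiber over the trivial coset.

The set of frames whose orbit is dense in their fiber is $D_k$-stable. It therefore contains all frames over a very general point. Finally, the $k$-jet of $f^m$ at $x$ is $f_k^m(r)\circ r^{-1}$ for any $r\in P_x$, which gives~\eqref{gauge}.
\end{proof}

If $D_k$ acts on a variety $Y$, then a point of $Y$ fixed by $G$ defines an $f$-invariant rational section of the associated bundle $R_k\times_{D_k}Y$. We shall use this repeatedly.

\begin{lemma}\label{iterate}
If an iterate of $f$ preserves a tensor field, then so does $f$.
\end{lemma}

\begin{proof}
Let $f^m$ preserve a section $s$ of $W(X)$, where $W$ has highest weight~$\lambda$. Project $s\otimes f^*s\otimes\dots\otimes(f^{m-1})^*s$ to the irreducible representation of highest weight $m\lambda$. By the Borel--Weil theorem this projection is multiplication of sections of line bundles on the flag variety, so the result is not zero. It satisfies~\eqref{tensor}.
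\end{proof}

\subsection{Jet groups and connections}\label{jets}
The Lie algebra of $D_k$ is $\dd^0\oplus\dots\oplus\dd^{k-1}$, where $\dd^j$ is the space of homogeneous polynomial vector fields of degree $j+1$. We have $\dd^j=S^j\oplus E^j$. Here $S^j$ consists of the fields of divergence zero, and $E^j$ of the polynomial multiples of $e=\sum x_i\partial_i$. These are non-isomorphic irreducible modules under $S^0=\mathfrak{sl}_n$.

For an algebraic subgroup $G\subseteq D_k$, let $G_1$ be its image in $\GL_n$. Let $\g^j\subseteq\dd^j$ consist of the components in $\dd^j$ of those elements of $\operatorname{Lie}G$ whose lower components vanish. Then $[\g^i,\g^j]\subseteq\g^{i+j}$ for $i+j<k$.

\begin{lemma}\label{graded}
Let $k\geq2$ and $G_1\supseteq\SL_n$. Then $\g^1$ is one of $0$, $E^1$, $S^1$, $\dd^1$. If $\g^1\supseteq S^1$, then $\g^j\supseteq S^j$ for $1\leq j<k$. If $\g^1=\dd^1$, then $\g^j=\dd^j$ for $1\leq j<k$.
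\end{lemma}

\begin{proof}
Each $\g^j$ is an $\mathfrak{sl}_n$-submodule of $\dd^j$, which gives the first assertion. The second follows by induction, since $[x_2^2\partial_1,x_1^{j+1}\partial_2]$ is a non-zero element of $S^{j+1}$. For the third, note that $[x_2^{j+1}\partial_1,x_1e]$ has divergence $(n+1)x_2^{j+1}\neq0$.
\end{proof}

The group $D_2$ acts affinely on the space $\mathcal A$ of Christoffel symbols at $0$ of torsion-free connections. The kernel of $D_2\to\GL_n$, which is $\dd^1$, acts by translations. Sections of the bundle associated to $\mathcal A/E^1$ are \emph{projective connections}. Sections of the bundle associated to $\mathcal A/S^1$ are connections on~$K_X$.

We recall the classical facts about a projective connection; see~\cite[Chapter~IV]{Ko}. It determines a principal $\PGL_{n+1}$-bundle $Q$ with a connection, naturally and by rational formulas. It also determines a section $\tau$ of the associated $\PP^n$-bundle, whose covariant derivative identifies $T_xX$ with the tangent space of the fiber at~$\tau(x)$. The connection on $Q$ is flat if and only if a certain tensor vanishes. This is the projective Weyl tensor if $n\geq3$, and the Liouville tensor, a section of $\Omega^1_X\otimes K_X$, if $n=2$. In both cases it belongs to an irreducible representation of dimension greater than one.

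\subsection{Two results on harmonic maps}\label{harmonic}
A hermitian metric $h$ on a flat bundle $(E,\nabla)$ gives a decomposition $\nabla=\nabla_h+\theta+\theta^*$, where $\nabla_h$ is unitary and $\theta$ is an $\operatorname{End}E$-valued $(1,0)$-form. The metric is \emph{pluriharmonic} if $\nabla_h^{0,1}$ defines a holomorphic structure for which $\theta$ is holomorphic, and $\theta\wedge\theta=0$. In this case
\begin{equation}\label{omega}
\omega=\sqrt{-1}\,\tr(\theta\wedge\theta^*)
\end{equation}
is a closed semipositive $(1,1)$-form. Its kernel is that of $\theta\colon TX\to\operatorname{End}E$.

The next theorem is due to Mochizuki~\cite[Chapters 7 and~16]{Mo}. The metric in it is the $\sqrt{-1}$-wild harmonic metric, which on a suitable blow-up is adapted to the Deligne--Malgrange filtration.

\begin{theorem}\label{mochizuki}
Every simple flat connection $E$ on $X$ carries, over a dense Zariski open set, a distinguished pluriharmonic metric $h$, unique up to a constant factor, with the following properties.
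\begin{enumerate}
\item[(a)] If $g\colon X\dashrightarrow X$ is dominant and $g^*E$ is simple, then $g^*h$ is the distinguished metric of $g^*E$.
\item[(b)] The holomorphic bundle $(E,\nabla_h^{0,1})$ has an algebraic structure for which $\theta$ is algebraic.
\item[(c)] In a rational frame of $E$, the matrices of $h$ and $h^{-1}$ have moderate growth.
\end{enumerate}
\end{theorem}

We also need an estimate of Simpson~\cite[Section~2]{Si}. If $\theta=B\,dz$ along a holomorphic disk, then $\Delta\log|B|^2\geq c_0|[B,B^*]|^2/|B|^2$ with an absolute constant $c_0>0$. For nilpotent $B$ we have $|[B,B^*]|\geq c_1|B|^2$, where $c_1>0$ depends only on the rank. Suppose that all values of $\theta$ are nilpotent. Ahlfors' lemma then bounds $\omega$ on every holomorphic disk by a fixed multiple of the Poincar\'e metric. Near a normal crossing boundary, $\omega$ is thus dominated by a product of Poincar\'e metrics of disks and punctured disks. In particular, \emph{$\omega$ has finite mass}.

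The non-archimedean counterpart of Theorem~\ref{mochizuki} originates with Gromov and Schoen~\cite{GS}. In the quasi-projective setting it is due to Brotbek, Daskalopoulos, Deng and Mese~\cite{BDDM}, and to Deng and Mese~\cite{DM}.

\begin{theorem}\label{building}
Let $U$ be a smooth quasi-projective variety and $K$ a non-archimedean local field. To each semisimple representation $\rho\colon\pi_1(U)\to\GL_r(K)$ one can attach algebraic sections $s_j(\rho)$ of $\Sym^j\Omega^1_U$, $j\geq1$, with the following properties.
\begin{enumerate}
\item[(a)] They depend only on the conjugacy class of $\rho$, and they commute with pull-back by dominant morphisms.
\item[(b)] If they all vanish, then $\rho$ has bounded image.
\end{enumerate}
\end{theorem}

Here $s_j(\rho)$ is the $j$th power sum of the branches of a multivalued logarithmic $1$-form. This form is the $(1,0)$-part of the differential of a $\rho$-equivariant pluriharmonic map of logarithmic energy growth into a Bruhat--Tits building.

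\subsection{Invariant positive forms}

\begin{lemma}\label{positive}
Let $\omega$ be a smooth closed semipositive $(1,1)$-form of finite mass on a dense Zariski open set $U\subseteq X$, positive definite at some point. If $f^*\omega=\omega$ on a dense Zariski open set, then $f$ preserves a tensor field.
\end{lemma}

\begin{proof}
Let $\omega_X$ be a K\"ahler form in a very ample class. By the Skoda--El Mir theorem, the extension of $\omega$ by zero is a closed positive current. Write it as $\eta+dd^c\varphi$ with $\eta$ smooth. Its non-pluripolar volume is $\int_U\omega^n>0$. Darvas and Xia~\cite[Proposition~3.6]{DX} showed that in this situation there are $\varepsilon>0$ and an $\eta$-plurisubharmonic function $\chi\leq\varphi$ with $\eta+dd^c\chi\geq\varepsilon\omega_X$.

Let $g\colon\Gamma\to X$ be a morphism from a smooth projective curve whose image meets $U$ and is not contained in $\{\chi=-\infty\}$. The positive measures $g^*\eta+dd^c(\varphi\circ g)$ and $g^*\eta+dd^c(\chi\circ g)$ both have total mass $\int_\Gamma g^*\eta$. The first is the sum of $g^*\omega$ and finitely many atoms. Since $\chi\leq\varphi$, the second has atoms at least as large at the same points. It also dominates $\varepsilon g^*\omega_X$. Hence
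\begin{equation}\label{curve}
\varepsilon\int_\Gamma g^*\omega_X\leq\int_{g^{-1}(U)}g^*\omega\leq\int_\Gamma g^*\eta.
\end{equation}
Given $m$, let $\Gamma$ be a sufficiently general intersection of $n-1$ hyperplane sections. Apply the left inequality in~\eqref{curve} to $f^m|_\Gamma$ and the right one to the inclusion of~$\Gamma$. Invariance of $\omega$ gives
\[
\deg f^m=\int_\Gamma(f^m)^*\omega_X\leq\varepsilon^{-1}\int_X\eta\wedge\omega_X^{n-1}.
\]
By the Khovanskii--Teissier inequalities, the graphs of the $f^m$ have bounded degree in $X\times X$. In particular their topological degrees are bounded, so $f$ is birational.

If $f$ has finite order, then it has a non-constant invariant function and we are done. Otherwise the closure of the set of these graphs in the Chow variety has an irreducible component $\Sigma$ of positive dimension. Being the graph of a birational map commuting with $f$ is a constructible condition. So a general $t\in\Sigma$ is the graph of such a map~$g_t$. Differentiating $g_t\circ g_{t_0}^{-1}$ at a general point $t_0$ yields a rational vector field $\xi\neq0$ with $f^*\xi=\xi$.
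\end{proof}

\section{Proof of Theorem~\ref{thm3}}

\noindent
Pull-back by $f$ is exact, and $f^*E$ has the same length as~$E$. Hence $f^*$ takes composition factors of $E$ to simple connections and permutes their isomorphism classes. By Lemma~\ref{iterate} we may replace $f$ by an iterate. We may thus assume that $E$ is simple, of rank~$r$.

Let $h$ and $\theta$ be as in Theorem~\ref{mochizuki}. By~(a) and uniqueness, the isomorphism $f^*E\cong E$ takes $f^*h$ to a constant multiple of~$h$. It therefore takes $f^*\theta$ to~$\theta$. By~(b), each $\tr(\theta^j)$ is a rational section of $\Sym^j\Omega_X^1$, and it is $f$-invariant. Since $f$ preserves no tensor field, these sections vanish for all $j\geq1$. So all values of $\theta$ are nilpotent. By \S\ref{harmonic}, the $f$-invariant form $\omega$ in~\eqref{omega} has finite mass.

The kernel of $\theta\colon TX\to\operatorname{End}E$ is algebraic by~(b), and $f$-invariant. Let $q$ be its generic rank. If $0<q<n$, its top exterior power is an invariant line in $\bigwedge^qTX$, contrary to the hypothesis. If $q=0$, then $\omega$ is positive definite somewhere, and Lemma~\ref{positive} gives a contradiction. Hence $\theta=0$, which means that $h$ is flat. Horizontal sections then have constant norm, so by~(c) they have moderate growth in a rational frame. We have shown:
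\begin{equation}\label{unitary}
\parbox{0.8\textwidth}{every simple flat connection $E$ with $f^*E\cong E$ has regular singularities and unitary monodromy.}
\end{equation}

Let $\rho\colon\pi_1(U)\to\GL_r(\C)$ be the monodromy of~$E$. It is irreducible because $E$ is simple and regular. Choose a dense Zariski open set $U'\subseteq U$ on which $f$ is a morphism into $U$ and the isomorphism $f^*E\cong E$ is defined. With $\iota\colon U'\to U$ the inclusion, we have
\begin{equation}\label{conj}
\rho\circ f_*\cong\rho\circ\iota_*.
\end{equation}
For any field automorphism $\sigma$ of $\C$, the representation $\sigma\circ\rho$ is again irreducible and satisfies~\eqref{conj}. By the Riemann--Hilbert correspondence~\cite{De}, it is the monodromy of a simple regular connection which is isomorphic to its pull-back by~$f$. By~\eqref{unitary}, $\sigma\circ\rho$ is unitary.

It follows that $|\sigma(\tr\rho(\gamma))|\leq r$ for all $\sigma$ and~$\gamma$, so the traces of $\rho$ are algebraic numbers. As $\rho$ is irreducible and $\pi_1(U)$ is finitely generated, we may assume after conjugation that $\rho$ takes values in $\GL_r(F)$ for a number field~$F$. Then~\eqref{conj} holds over~$F$, and $\rho$ is bounded at every archimedean place.

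Let $v$ be a finite place of $F$, and regard $\rho$ as a representation over~$F_v$. By~\eqref{conj} and Theorem~\ref{building}(a), the differentials $s_j(\rho)$ are $f$-invariant. They must therefore vanish, and $\rho$ is bounded at~$v$ by Theorem~\ref{building}(b). By finite generation, $\rho$ is integral at all but finitely many places. So the entries of the matrices $\rho(\gamma)$ have a common denominator and bounded conjugates, and the image of $\rho$ is finite. For a regular connection the monodromy group is Zariski dense in the differential Galois group, which is thus finite as well. \qed

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{main}

\noindent
If~\eqref{tensor} holds, then $\phi^*s$ is proportional to $s$ for every iterate~$\phi$. This is a non-trivial first-order condition, since $\GL_n$ fixes no line in~$W$. If~\eqref{eigen} holds, every iterate satisfies the non-trivial second-order equation $d(\phi^*\Theta/\Theta)=0$. This proves one implication of Theorem~\ref{thm1}.

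From now on suppose that $f$ preserves no tensor field. It suffices to treat $k\geq2$, since lower orders follow by projection. Let $P$ and $G$ be as in Lemma~\ref{reduction}.

We first show that
\begin{equation}\label{sl}
G_1\supseteq\SL_n.
\end{equation}
Otherwise the image of $G_1$ in $\PGL_n$ is a proper algebraic subgroup. By Chevalley's theorem it is the stabilizer of a line in a representation of $\PGL_n$. This line has non-zero projection to some non-trivial irreducible summand~$W$. So $G$ fixes a point of $\PP(W)$, and $f$ preserves a tensor field, a contradiction.

Next we show that
\begin{equation}\label{s1}
\g^1\supseteq S^1.
\end{equation}
Suppose not. Then $\g^1\subseteq E^1$ by Lemma~\ref{graded}. Hence $G$ acts on the affine space $\mathcal A/E^1$ through $G_1$, which is reductive by~\eqref{sl}. An affine action of a reductive group has a fixed point, so $f$ preserves a rational projective connection. Its Weyl or Liouville tensor is $f$-invariant and hence zero. The bundle $Q$ of \S\ref{jets} is therefore flat. Moreover, $f$ lifts to a rational map $\Phi$ of $Q$ which commutes with $L=\PGL_{n+1}$ and respects both the connection and the section~$\tau$.

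Let $H\subseteq L$ be the differential Galois group of~$Q$. Theorem~\ref{thm3} applies to the adjoint bundle of~$Q$. It shows that the identity component $H^\circ$ acts trivially on the composition factors of the faithful $H$-module $\operatorname{Lie}L$. So $H^\circ$ is unipotent.

The rational first integrals of the horizontal foliation of $Q$ form the function field of $H\backslash L$, by means of an $L$-equivariant rational map $Q\dashrightarrow H\backslash L$. This field is stable under~$\Phi^*$. Thus $\Phi$ induces an $L$-equivariant self-map of $H\backslash L$, necessarily of the form $H\ell\mapsto H\gamma\ell$ with $\gamma$ normalizing~$H$. Let $M$ be the Zariski closure of the group generated by $H$ and~$\gamma$. The composite $Q\dashrightarrow M\backslash L$ is $\Phi$-invariant and constant on horizontal leaves. So it defines a horizontal $\Phi$-invariant reduction of $Q$ to~$M$.

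As $M/H$ is commutative, the derived group of $M^\circ$ lies in $H^\circ$, and $M^\circ$ is solvable. By Borel's fixed point theorem, $M$ has a finite orbit in~$\PP^n$. This orbit defines an invariant horizontal algebraic multisection of the $\PP^n$-bundle. Since $\tau$ is nowhere horizontal, $\tau(x)$ does not lie on the multisection for general~$x$. Join $\tau(x)$ by lines to the $p\geq1$ points of the multisection over~$x$. This gives $p$ directions in $T_xX$, whose product is an $f$-invariant rational line subbundle of $\Sym^pTX$. This contradicts the hypothesis and proves~\eqref{s1}.

We now claim that
\begin{equation}\label{claim}
\text{if $\g^1=S^1$, then $f$ has an eigenform.}
\end{equation}
Indeed, $G$ then acts on $\mathcal A/S^1$ through $G_1$. As before, it has a fixed point, so $f$ preserves a rational connection $\nabla$ on~$K_X$. Choose a rational $n$-form $\Omega\neq0$ and write $\nabla\Omega=\alpha\otimes\Omega$ and $f^*\Omega=J\Omega$. Invariance of $\nabla$ means that
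\begin{equation}\label{alpha}
f^*\alpha-\alpha=dJ/J.
\end{equation}
Hence $d\alpha$ is $f$-invariant. If it is not zero, then $n=2$ by our hypothesis, and $d\alpha$ is an eigenform. So assume $d\alpha=0$.

The map $f^*$ acts on $H^0(X,\Omega_X^1)$, and an eigenvector would satisfy~\eqref{tensor}. Thus this space is zero, and so are $H^1(X,\C)$ and $\operatorname{Pic}^0X$. Write the residue divisor of $\alpha$ as $\sum_{i=0}^l\lambda_iZ_i$, where the $Z_i$ are $\Q$-divisors and $\lambda_0=1,\lambda_1,\dots,\lambda_l$ are linearly independent over~$\Q$. Its class in $H^2(X,\C)$ vanishes, hence so does that of each~$Z_i$. So $NZ_i=\operatorname{div}g_i$ for some $N\geq1$ and $g_i\in\C(X)^*$. A closed rational $1$-form without residues is exact because $H^1(X,\C)=0$. Therefore
\[
\alpha=du+\frac1N\sum_{i=0}^l\lambda_i\frac{dg_i}{g_i}\qquad\text{with }u\in\C(X).
\]
Comparing residues in~\eqref{alpha} gives $\operatorname{div}(f^*g_0/g_0)=N\operatorname{div}J$. So $\Omega^{\otimes N}/g_0$ is an eigenform, and~\eqref{claim} follows.

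Suppose now that $f$ has no eigenform. By~\eqref{s1}, \eqref{claim} and Lemma~\ref{graded}, we have $\g^j=\dd^j$ for $1\leq j<k$. The group $\det G_1$ is infinite, for otherwise $G$ would fix a power of the standard volume form and $f$ would have an eigenform. With~\eqref{sl} we obtain $G=D_k$, and~\eqref{gauge} gives $\G_k(f)=J_k$. This completes the proof of Theorem~\ref{thm1}.

Finally, let $\Theta$, of degree $N$, and $A$ be as in Theorem~\ref{thm2}. Over the set where $\Theta$ is regular and non-zero, let $P'$ consist of the frames $r$ with
\[
r^*\Theta=\big(a+O(|x|^k)\big)(dx_1\wedge\dots\wedge dx_n)^{\otimes N}\qquad\text{for some }a\in A.
\]
This is a closed $f_k$-invariant principal subbundle, with group
\[
G'=\big\{\phi\in D_k:\det D\phi=b+O(|x|^k)\text{ for some }b\in B'\big\},\qquad B'=\{b:b^N\in A\}.
\]
Replace $P$ by a translate which meets $P'$ over a very general point. By density of orbits, $P\subseteq P'$ after shrinking~$U$, and so $G\subseteq G'$. In view of~\eqref{gauge}, it remains to prove that $G=G'$.

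The kernel of $G'\to\GL_n$ is connected, with Lie algebra $S^1\oplus\dots\oplus S^{k-1}$. By~\eqref{s1} and Lemma~\ref{graded}, the kernel of $G\to\GL_n$ has at least the same dimension, so the two kernels coincide. Together with~\eqref{sl}, this reduces the problem to showing that $\det G_1=B'$.

If this fails, then $\det G_1$ is a finite group, of order $\mu<|B'|$. So there is a rational section $\Theta'\neq0$ of $K_X^{\otimes\mu}$ with $f^*\Theta'=\Theta'$. Write $\mu=qN+\nu$ with $0\leq\nu<N$. The section $\Theta'/\Theta^q$ of $K_X^{\otimes\nu}$ is multiplied by $c^{-q}$ under~$f^*$. Minimality of $N$ gives $\nu=0$. Then $\Theta'/\Theta^q$ is a function, and it must be constant. Hence $c^q=1$ and $|B'|=N|A|\leq Nq=\mu$, a contradiction. \qed

\section{Proof of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By Theorems~\ref{thm1} and~\ref{thm2}, it suffices to show that $f$ preserves no web. An invariant web is a surface in $\PP(TX)$ whose components dominate $X$ and are permuted by~$f$. Some iterate of $f$ induces a birational map of one component~$Y$. This map preserves the tautological foliation of~$Y$. Its dynamical degree is greater than one, as $Y\to X$ is generically finite. By Cantat and Favre~\cite{CF}, a birational surface map of dynamical degree greater than one which preserves a foliation is exceptional. Composing with $Y\to X$ shows that $f$ is exceptional.
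\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
The form $dx\wedge dy$ is an eigenform of degree~$1$, so again we only have to exclude an invariant web. Represent such a web by a symmetric differential $s$ with coprime polynomial coefficients and without repeated factors. Since $f$ is an automorphism of~$\C^2$, $f^*s$ is a constant multiple of~$s$. The zero set of the discriminant of $s$ is thus invariant, and hence empty by~\cite{BS}. So the directions of the web form an unramified covering of~$\C^2$, which is trivial. An iterate of $f$ then preserves an algebraic foliation, contrary to~\cite{Br}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Fix $k\geq2$. Let $Z$ be the Zariski closure of the set of $k$-jets of $\psi$ in the variety of $k$-jets of parametrized curves in~$X$. We must show that $Z$ is this whole variety.

The set $Z$ is irreducible and dominates~$X$. By the functional equation, $f^m$ maps $Z$ into itself over the set where $f^m$ is regular. For very general~$x$, choose $w\in Z_x$ with non-zero velocity. The jets $\phi\in J_k$ with source $x$ and $\phi\circ w\in Z$ form a closed set containing the jets of all iterates. By Lemma~\ref{reduction}, this set contains $rGr^{-1}$ for $r\in P_x$.

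By \S\ref{main} we may assume that $G$ contains the $k$-jets of all germs with Jacobian~$1$. These act transitively on jets of curves with non-zero velocity. Indeed, after a linear change of determinant~$1$, such a curve has the form $(a_1(t),\dots,a_n(t))$ with $a_1'(0)\neq0$. It is then the image of $t\mapsto(t,0,\dots,0)$ under
\[
(x_1,\dots,x_n)\mapsto\Big(a_1(x_1),\ a_2(x_1)+\frac{x_2}{a_1'(x_1)},\ a_3(x_1)+x_3,\ \dots,\ a_n(x_1)+x_n\Big),
\]
which has Jacobian~$1$. Hence $Z_x$ is the whole fiber for very general~$x$, and the conclusion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Amerik and F. Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008), 509--545.

\bibitem{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. \textbf{103} (1991), 69--99.

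\bibitem{Be} W. Bergweiler, \emph{Solution of a problem of Rubel concerning iteration and algebraic differential equations}, Indiana Univ. Math. J. \textbf{44} (1995), 257--268.

\bibitem{BR} M. Boshernitzan and L. A. Rubel, \emph{Coherent families of polynomials}, Analysis \textbf{6} (1986), 339--389.

\bibitem{BDDM} D. Brotbek, G. Daskalopoulos, Y. Deng and C. Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.

\bibitem{BKT} Y. Brunebarbe, B. Klingler and B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. \textbf{162} (2013), 2797--2813.

\bibitem{Br} M. Brunella, \emph{Minimal models of foliated algebraic surfaces}, Bull. Soc. Math. France \textbf{127} (1999), 289--305.

\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

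\bibitem{CF} S. Cantat and C. Favre, \emph{Sym\'etries birationnelles des surfaces feuillet\'ees}, J. Reine Angew. Math. \textbf{561} (2003), 199--235; corrigendum, ibid. \textbf{582} (2005).

\bibitem{CL} S. Cantat and F. Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009), 2927--2978.

\bibitem{Ca} G. Casale, \emph{Enveloppe galoisienne d'une application rationnelle de $\PP^1$}, Publ. Mat. \textbf{50} (2006), 191--202.

\bibitem{CD} G. Casale and D. Davy, \emph{Galois groupoid and confluence of difference equations}, preprint, 2020.

\bibitem{DX} T. Darvas and M. Xia, \emph{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. \textbf{28} (2024), 1957--1993.

\bibitem{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math., vol.~163, Springer, 1970.

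\bibitem{DM} Y. Deng and C. Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.

\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

\bibitem{Ko} S. Kobayashi, \emph{Transformation Groups in Differential Geometry}, Springer, 1972.

\bibitem{Ma} B. Malgrange, \emph{Le groupo\"{\i}de de Galois d'un feuilletage}, Monogr. Enseign. Math. \textbf{38} (2001), 465--501.

\bibitem{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem{PV} V. L. Popov and E. B. Vinberg, \emph{Invariant theory}, in: Algebraic Geometry IV, Encyclopaedia Math. Sci., vol.~55, Springer, 1994.

\bibitem{Ritt} J. F. Ritt, \emph{Transcendental transcendency of certain functions of Poincar\'e}, Math. Ann. \textbf{95} (1926), 671--682.

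\bibitem{SS} R. Sch\"afke and M. F. Singer, \emph{Consistent systems of linear differential and difference equations}, J. Eur. Math. Soc. \textbf{21} (2019), 2751--2792.

\bibitem{Si} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem{SiSt} I. M. Singer and S. Sternberg, \emph{The infinite groups of Lie and Cartan, I}, J. Analyse Math. \textbf{15} (1965), 1--114.

\end{thebibliography}

\end{document}
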